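# The first two Betti numbers of closed arithmetic hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ we construct closed hyperbolic $n$-manifolds with $b_1=0$, or with any prescribed $b_1$, and with arbitrarily large injectivity radius. For $n\ge5$ they are orientable and occur in every arithmetic commensurability class of simplest type. In contrast, every closed arithmetic hyperbolic orbifold of sufficiently large dimension has $b_2>0$. Hence arithmetic hyperbolic rational homology spheres exist in only finitely many dimensions.

## 1. Introduction

How little rational homology can a closed hyperbolic $n$-manifold have? Manifolds with $b_1=0$ were known in the following dimensions.

- For $n=3$ there are examples of arbitrarily large injectivity radius, by Calegari–Dunfield [CD] and Boston–Ellenberg [BE].
- For $n=4,5$ there are examples verified by computer. Chen [Ch] found the first ones in dimension 5, a finite family built from 4-dimensional examples.
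- For $n=7$, Bergeron and Clozel [BC2] proved that all congruence manifolds of triality type have $b_1=0$.

To my knowledge no example was known for $n=6$ or for any $n\ge8$.

In the other direction, many arithmetic manifolds acquire cohomology after passing to a finite cover [Mi, MR, Li, BC1]. Emery [Em] used the Euler characteristic to exclude arithmetic rational homology spheres in even dimensions $n\ge6$. That method gives nothing in odd dimensions.

An arithmetic manifold is *of simplest type* if it comes from a quadratic form. In even dimensions all arithmetic manifolds are of this type.

**Theorem A.** *Let $n\ge5$, and let $\mathcal C$ be any commensurability class of closed arithmetic hyperbolic $n$-manifolds of simplest type. For every integer $\ell\ge0$ and every $R>0$, the class $\mathcal C$ contains a closed orientable manifold with $b_1=\ell$ and injectivity radius greater than $R$. For $n=4$ the same holds, without orientability, in the class of Theorem B.*

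Some examples are explicit, and have more vanishing.

**Theorem B.** *Let $n\ge4$ and $u=(1+\sqrt5)/2$. Give $L=\mathbb Z[u]^{n+1}$ the form $-ux_0^2+x_1^2+\dots+x_n^2$. Let $\mathfrak a$ be a nonzero proper ideal, prime to $2$, modulo which $-u$ is a square; for example $\mathfrak a=(u+3)^r$. Let*
$$\Gamma(\mathfrak a)=\{g\in SO(L):g\equiv1 \bmod \mathfrak a\}$$
*act on the space $\mathbb H^n$ of negative lines. Then $M=\Gamma(\mathfrak a)\backslash\mathbb H^n$ is a closed manifold, orientable when $n$ is odd, and*
$$b_j(M)=0\quad\text{for every odd } j<n/3 .$$
*Moreover the holonomy representation of $M$ is locally rigid in $PGL_{n+1}(\mathbb R)$.*

**Theorem C.** *There is an $n_0$ such that, for $n\ge n_0$, every cocompact arithmetic lattice $\Gamma<\operatorname{Isom}(\mathbb H^n)$ has $b_2(\Gamma)>0$. In particular there is no arithmetic hyperbolic rational homology sphere of dimension $n\ge n_0$.*

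In Theorem C the lattice may be of any arithmetic type, over any field, and may have torsion. The constant $n_0$ is absolute, but I have not computed it.

The difference between the two degrees comes from a sign. By Bergeron–Millson–Moeglin [BMM], low-degree cohomology of congruence manifolds of simplest type is spanned by totally geodesic cycles. We construct torsion-free groups in which every such cycle has its normal bundle negated by some element. This kills the cycles of odd codimension. In codimension two the sign is $+1$, and we show that it produces a dominant main term in the norm of a theta lift.

Theorems A and B use [BMM] and [BC1], which rest on Arthur's endoscopic classification. The outstanding hypotheses of that classification are established in the preprints [AGIKMS, HD]. Theorem C is independent of Arthur's work.

Several tools are borrowed. Spinor norms control orientations of cycles in [MR]. Covers are built by cutting along hypersurfaces in [Mi, Lu]. Spectral gaps detect cycles in [Be], and the Rallis inner product formula produces cohomology in [Li].

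## 2. A vanishing criterion

In §§2–5, $F\ne\mathbb Q$ is a totally real field and $(V,q)$ is a quadratic space over $F$ of dimension $m=n+1\ge5$, with $q(x)=(x,x)$. It has signature $(n,1)$ at one real place $v_0$ and is positive definite at the others. These data give all closed classes of simplest type for $n\ge 4$.

Put $\delta=\det V$. The spinor norm is normalized by $\operatorname{sn}(r_y)=q(y)$ for the reflection $r_y$, so $\operatorname{sn}(-1)=\delta$. An isometry preserves the sheets of the hyperboloid exactly when its spinor norm is positive at $v_0$. Write $\Omega=SO\cap\ker\operatorname{sn}$. Isometries of nondegenerate subspaces are extended by the identity.

We use the following standard facts [OM].

**(Q1)** Over a $\mathfrak p$-adic field, $\operatorname{sn}$ is surjective on $SO$ in dimension at least 3. There is a unique anisotropic space $D$ of dimension 4, and none of larger dimension.

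**(Q2)** An $F$-space of dimension at least 4 represents every element of $F^\times$ that it represents at all real places.

**(Q3)** (Strong approximation.) If $Y\subset V$ has dimension at least 3 and is indefinite at $v_0$, then $\Omega(Y)$ is dense in the restricted product of the groups $\Omega(Y_\mathfrak p)$.

A totally positive $j$-dimensional subspace $U\subset V$ defines a totally geodesic subspace $\mathbb H_U\subset\mathbb H^n$, consisting of the negative lines orthogonal to $U$. Once a sheet is chosen, its normal bundle is identified with $U_{v_0}$. Let $\Gamma'$ be a torsion-free congruence subgroup of $SO(V)$ preserving the sheets. An orientation of $U$ then gives a class $c(U)\in H^j(\Gamma',\mathbb R)$. Let $S^2_0$ denote the trace-free part of $\operatorname{Sym}^2V_{v_0}$.

**Theorem 2.1** ([BMM, Theorems 1.5 and 1.7]). *For $j<n/3$ the classes $c(U)$ span $H^j(\Gamma',\mathbb R)$. For $n\ge4$, the space $H^1(\Gamma',S_0^2)$ is spanned by the classes of the hypersurfaces $\mathbb H_{Fx}$ with coefficient the trace-free part of $x\otimes x$.*

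**Lemma 2.2.** *Let $\Gamma<O(V)$ be a sheet-preserving lattice containing a congruence subgroup of $SO(V)$, and let $j<n/3$ be odd. Suppose that for every totally positive $U$ of dimension $j$, some $\gamma\in\Gamma$ acts as $-1$ on $U$. Then $H^j(\Gamma,\mathbb R)=0$. If $j=1$, then also $H^1(\Gamma,S_0^2)=0$.*

*Proof.* Choose $\Gamma'$ as above, normal in $\Gamma$. Then $H^j(\Gamma,\mathbb R)=H^j(\Gamma',\mathbb R)^{\Gamma}$ is spanned by the averages of the $c(U)$ over $\Gamma/\Gamma'$. The element $\gamma$ preserves $\mathbb H_U$ and multiplies its co-orientation by $(-1)^j$. So $\gamma\, c(U)=-c(U)$, and the average vanishes. The second statement follows in the same way, since $\gamma$ fixes $x\otimes x$. ∎

Let $\mathsf H$ be the $\mathcal O_\mathfrak p$-lattice with basis $e,f$, where $q(e)=q(f)=0$ and $(e,f)=1$. For a unit $t$, the isometry $e\mapsto te$, $f\mapsto t^{-1}f$ has determinant 1 and spinor norm $t$.

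**Lemma 2.3.** *If a lattice in $V_\mathfrak p$ contains $\mathsf H^{j+1}$, then any $j$ vectors of $V_\mathfrak p$ are orthogonal to some orthogonal summand $\mathsf H$ of that lattice.*

*Proof.* Project the vectors to the span of $\mathsf H^{j+1}$. By induction it suffices to place a primitive $x\in\mathsf H^a$ in a summand $\mathsf H$ with complement $\mathsf H^{a-1}$. Some standard basis vector $f$ has $(x,f)$ a unit, and we rescale $x$ so that $(x,f)=1$. Since $q(x)\in2\mathcal O_\mathfrak p$, the vectors $x-\frac12q(x)f$ and $f$ span a copy of $\mathsf H$. Its complement is isometric to $f^\perp/\mathcal O_\mathfrak pf\cong\mathsf H^{a-1}$. ∎

## 3. Proof of Theorem B

The ideal $(u+3)$ has norm 11, and $-u\equiv3\equiv5^2$ modulo it. By Hensel's lemma its powers satisfy the hypothesis.

The group $\Gamma(\mathfrak a)$ is torsion-free by Minkowski's argument, because each odd prime $p$ has ramification index less than $p-1$ in $\mathbb Q(\sqrt5)$. Its action on $\mathbb H^n$ is that of the group $\Gamma$ of sheet-preserving elements of $\pm\Gamma(\mathfrak a)$. For $n$ odd, $\Gamma\subset SO(V)$, so $M$ is orientable.

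Let $j$ be odd with $n\ge3j+1$. We first show that $L_\mathfrak p\supset\mathsf H^{j+1}$ for every $\mathfrak p$.

For odd $\mathfrak p$, a unimodular lattice of rank at least 3 splits off $\mathsf H$, and $m\ge2j+3$.

The completion at 2 contains a primitive cube root of unity $\zeta$. The vectors $(1,\zeta,\zeta^2)$ and $\frac13(1,\zeta^2,\zeta)$ give
$$\langle1,1,1\rangle\cong\mathsf H\perp\langle3\rangle\cong\mathsf H\perp\langle-1\rangle .$$
In $\langle1,-1,-u\rangle$, the vectors $(1,1,0)$ and $(u+1,u,u)$ span a copy of $\mathsf H$. Hence $\langle1,1,1,1,-u\rangle\supset\mathsf H^2$. The remaining $n-4\ge3(j-1)$ coordinates supply $\mathsf H^{j-1}$.

Now let $U$ be totally positive of dimension $j$, and put $Y=U^\perp$, so that $\dim Y\ge4$. The number $-u$ is negative exactly at $v_0$. By (Q2) there are $y,z\in Y$ with $q(y)=1$ and $q(z)=-u$. Put $g=r_yr_z$. The coset $g\,\Omega(Y_\mathfrak p)$ consists of the elements of $SO(Y_\mathfrak p)$ of spinor norm $-u$.

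- If $\mathfrak p\mid\mathfrak a$, this coset contains $1$, because $-u$ is a square in $F_\mathfrak p$.
- For every $\mathfrak p$ it meets $SO(L_\mathfrak p)$, by Lemma 2.3, because $-u$ is a unit.

By (Q3) some $h\in g\,\Omega(Y)$ lies in $\Gamma(\mathfrak a)$. It fixes $U$ pointwise and exchanges the sheets. So $-h\in\Gamma$ acts as $-1$ on $U$, and Lemma 2.2 gives $b_j(M)=0$.

Finally, $\mathfrak{sl}_{n+1}=\mathfrak{so}(n,1)\oplus S^2_0$. The first summand has $H^1=0$ by Calabi–Weil rigidity, and the second by Lemma 2.2. Weil's criterion gives local rigidity. ∎

## 4. Orientable examples in every class

**Proposition 4.1.** *Let $n\ge5$ and $R>0$, and let $P\subset V$ be a plane that is indefinite at $v_0$. There are a prime $\mathfrak p_1$, a lattice $\Lambda\subset V_{\mathfrak p_1}$, and a descending sequence of congruence subgroups $\Gamma_r\subset\Omega(V)$ such that:*

1. *every totally positive vector is negated by an element of $\Gamma_r$;*
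2. *for large $r$, the group $\Gamma_r$ is torsion-free and $\Gamma_r\backslash\mathbb H^n$ has injectivity radius greater than $R$;*
3. *$\gamma x\equiv\pm x \bmod \mathfrak p_1^r\Lambda$ for all $\gamma\in\Gamma_r$ and $x\in P\cap\Lambda$.*

Call a subgroup of $\Omega(V_\mathfrak p)$ *reversing* if each vector of $V_\mathfrak p$ is negated by one of its elements. To negate $x$ it suffices to find an isometry $h$ with
$$hx=x,\qquad\det h=(-1)^m,\qquad\operatorname{sn}h=\delta, \tag{1}$$
since then $-h\in\Omega(V_\mathfrak p)$.

*Proof.* **Step 1: reduction to local groups.** Fix a lattice $L\subset V$. Let $K_\mathfrak p\subset\Omega(V_\mathfrak p)$ be compact open subgroups, equal to $\Omega(L_\mathfrak p)$ for almost all $\mathfrak p$. Put $\Gamma_K=\Omega(V)\cap\prod K_\mathfrak p$.

This is a congruence subgroup of $SO(V)$. Indeed, the spinor norm takes finitely many values on an arithmetic group. Each nontrivial value is a nonsquare at some $\mathfrak p$, and is excluded by the open condition $g\in\Omega(V_\mathfrak p)$.

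If every $K_\mathfrak p$ is reversing, then $\Gamma_K$ has property 1. To see this, let $x$ be totally positive. By (Q2) choose $y\perp x$ with $q(y)=q(x)$. Then $g=r_xr_y\in\Omega(V)$ negates $x$. The coset $g\,\Omega(x_\mathfrak p^\perp)$ is the set of all elements of $\Omega(V_\mathfrak p)$ negating $x$, so it meets $K_\mathfrak p$. Now apply (Q3).

**Step 2: reversing groups exist at every prime.** If $\mathfrak p$ is odd and $L_\mathfrak p$ is unimodular, then $\Omega(L_\mathfrak p)$ is reversing. Indeed, Lemma 2.3 gives a summand $\mathsf H\perp x$, and $O(\mathsf H)$ realizes both determinants with every unit spinor norm. If $m=6$ and $V_\mathfrak p$ is hyperbolic, then $\Omega(\mathsf H^3)$ is reversing for any $\mathfrak p$, by the same lemma, since $\delta=-1$.

In all other cases $V_\mathfrak p$ contains $D$. For this it suffices that $V_\mathfrak p\perp(-D)$ have Witt index at least 4. By (Q1) and $m\ge6$, that fails only if $m=6$ and $V_\mathfrak p$ is hyperbolic. The group $\Omega(V_\mathfrak p)\cap\pm O(D)$ is compact. It is reversing, because $x^\perp\cap D$ is nondegenerate of dimension at least 3, so (Q1) solves (1).

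Any compact group $A\subset\Omega(V_\mathfrak p)$ preserves a lattice $\Lambda$. The groups
$$A[r]=A\cdot\{g\in\Omega(\Lambda):g\equiv1\bmod\mathfrak p^r\}$$
are compact and open, and they decrease to $A$. So we can choose a reversing $K_\mathfrak p$ at every prime.

**Step 3: auxiliary primes.** Let $\mathcal P$ be the finite set of monic polynomials of degree $m$ over $\mathcal O_F$ whose roots, at every real place, have modulus at most $e^{2R}$. It contains the characteristic polynomial of every element of translation length at most $2R$ in any $\Gamma_K$.

We choose compact reversing groups $A_i$ at one or two primes $\mathfrak p_i$. We then define $\Gamma_r$ by replacing $K_{\mathfrak p_i}$ with $A_i[r]$.

*If $m$ is even,* take $\mathfrak p_1$ at which $\delta$ is a square, and put $A_1=\{\pm1\}$.

*If $m$ is odd,* then $m\ge7$. Take two distinct odd primes at which $L$ and $L\cap P^\perp$ are unimodular and $\delta$ is a unit. By Chebotarev's theorem we may require that $-1$ be a nonsquare at $\mathfrak p_1$, and that every polynomial of $\mathcal P$ split at $\mathfrak p_2$.

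At $\mathfrak p_1$, choose a lattice $\Lambda_1\cong\mathsf H\perp\langle\delta\rangle$ orthogonal to $P$, and put
$$A_1=\Omega(V_{\mathfrak p_1})\cap\pm O(\Lambda_1).$$
For primitive $x\in\Lambda_1$, the reduction of $x^\perp\cap\Lambda_1$ is either a nondegenerate plane or $\langle\delta\rangle\perp\langle0\rangle$. In both cases it represents $\delta$. So some reflection in $O(\Lambda_1)$ solves (1). Projecting an arbitrary vector to the span of $\Lambda_1$ shows that $A_1$ is reversing.

At $\mathfrak p_2$, let $E=F_{\mathfrak p_2}(\sqrt\varepsilon)$ be the unramified quadratic extension, with $\varepsilon$ a unit. Give $\Lambda_2=\mathcal O_E^3$ the quadratic form $-\varepsilon\delta\sum z_i\bar z_i$. It is unimodular of rank $6<m$, so it embeds in $L_{\mathfrak p_2}$. Coordinatewise conjugation $\tau$ has determinant $-1$ and spinor norm $\delta$. The group $SU_3(F_{\mathfrak p_2})$ is perfect, so it lies in $\Omega$. Put
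$$A_2=SU(\Lambda_2)\cup(-\tau)\,SU(\Lambda_2)\subset\Omega(V_{\mathfrak p_2}).$$
By Witt's theorem and Hensel's lemma, $U(\Lambda_2)$ is transitive on primitive vectors of a given norm. So is $SU(\Lambda_2)$: the hermitian complement of such a vector contains a vector of unit norm, and rescaling that vector corrects the determinant. Hence every $x$ satisfies $sx=\tau x$ for some $s\in SU(\Lambda_2)$, and $-\tau s$ negates $x$. Thus $A_2$ is reversing.

Properties 1 and 3 now hold.

**Step 4: no short elements.** Let $\gamma\in\Gamma_r$ have translation length at most $2R$. This includes all torsion elements. Since $\mathcal P$ is finite, compactness shows that, once $r$ is large, $\gamma$ has the same characteristic polynomial as some $a_i\in A_i$, for each $i$. Also $\gamma$ is semisimple, since it lies in a compact group at a place other than $v_0$. We show that $\gamma=1$.

If $m$ is even, then $\gamma=\pm1$, and $-1$ does not preserve the sheets.

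Let $m$ be odd. Since $a_1^2\in SO(\Lambda_1)$, the eigenvalues of $\gamma^2$ are $\mu,\mu^{-1},1,\dots,1$. They lie in $F_{\mathfrak p_2}$. Since $a_2^2\in SU(\Lambda_2)$ is $E$-linear, every eigenvalue other than 1 has even multiplicity. So $\mu=\pm1$. The value $\mu=-1$ would give $\det_Ea_2^2=-1$. Hence $\gamma^2=1$.

Let $w$ be the multiplicity of the eigenvalue $-1$ of $\gamma$. We compute it at both primes.

- If $a_1\in SO(\Lambda_1)$, then $w\in\{0,2\}$. Otherwise $a_1=-h$, where $h\in O(\Lambda_1)$ has determinant $-1$ and spinor norm $\delta$. If $-h$ were unipotent on $\Lambda_1$, then $\operatorname{sn}h=\det\Lambda_1=-\delta$, a different square class. So $h$ has eigenvalues $-1,1,1$ on $\Lambda_1$, and $w=m-1$.
- If $a_2\in SU(\Lambda_2)$, then $w\in\{0,4\}$. Otherwise $a_2$ is antilinear on $E^3$. Multiplication by $\sqrt\varepsilon$ then exchanges its two generalized eigenspaces there, so $w=3+(m-6)=m-3$.

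For $m\ge7$ we have $\{0,2,m-1\}\cap\{0,4,m-3\}=\{0\}$. Hence $\gamma=1$. ∎

## 5. Proof of Theorem A

For $n\ge5$ take the groups $\Gamma_r$ of Proposition 4.1. They preserve orientation.

For $n=4$ take the sheet-preserving part of $\pm\Gamma((u+3)^r)$. These groups also have properties 1–3. Property 1 was proved in §3, and property 3 is clear. Property 2 holds because they form a descending chain of normal subgroups of a cocompact lattice, with trivial intersection.

By Lemma 2.2, $M=\Gamma_r\backslash\mathbb H^n$ has $b_1=0$. It remains to find, for large $r$, a cover with $b_1=\ell$. We use the following spectral gap.

**Theorem 5.1** ([BC1, Théorème 1.3]). *For $n\ge4$ there is $\epsilon_n>0$ such that, on every congruence hyperbolic $n$-manifold of simplest type, the nonzero eigenvalues of the Laplacian on 1-forms are at least $\epsilon_n$.*

Passing to an orientable congruence cover if necessary, it follows that every exact 2-form $\beta$ on $M$ satisfies
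$$\|d^*\beta\|^2\ge\epsilon_n\|\beta\|^2. \tag{2}$$

**Three hypersurfaces.** Fix a large $T$. Choose totally positive $x_1,x_2,x_3\in P\cap\Lambda$ whose hyperplanes are at mutual distance greater than $2T$. For $\gamma\in\Gamma_r$ and a suitable sign, the number
$$(\gamma x_i,x_j)\mp(x_i,x_j)$$
lies in $\mathfrak p_1^r$ times a fixed fractional ideal. It is bounded at the real places other than $v_0$. So it is either zero or, uniformly as $r\to\infty$, large at $v_0$. If it is zero and $i=j$, then $\gamma x_i=\pm x_i$, by the Cauchy–Schwarz inequality at a definite place.

The distance between disjoint hyperplanes satisfies $\cosh\operatorname{dist}=|(x,y)|/\sqrt{q(x)q(y)}$. Hence, for large $r$, the three hyperplanes project to connected embedded hypersurfaces $\Sigma_1,\Sigma_2,\Sigma_3\subset M$ with disjoint embedded $T$-neighbourhoods. By property 1, each is one-sided.

**Their complement has $b_1=0$.** Let $\Sigma=\bigcup\Sigma_i$, let $\mathcal N$ be its co-orientation local system, and let $Z=M\setminus\Sigma$. Then $Z$ is connected. With real coefficients there is an exact sequence
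$$0=H^1(M)\to H^1(Z)\to H^1(\Sigma;\mathcal N)\to H^2(M).$$
We show that the last map is injective.

Near $\Sigma$ the metric is $dt^2+\cosh^2t\,g_\Sigma$. Let $\alpha\neq0$ be a harmonic $\mathcal N$-valued 1-form on $\Sigma$. Up to a nonzero factor, its image is represented by
$$\beta=\chi(t)\cosh^{3-n}(t)\,dt\wedge\alpha .$$
Here $\chi\ge0$ is even, supported in $(-T,T)$, equal to 1 for $|t|\le T-1$, and satisfies $|\chi'|\le2$. Locally $*\beta=\pm\chi\,{*_\Sigma\alpha}$, so
$$\frac{\|d^*\beta\|^2}{\|\beta\|^2}=\frac{\int\chi'^2\cosh^{3-n}t\,dt}{\int\chi^2\cosh^{3-n}t\,dt}.$$
Since $n\ge4$, this is less than $\epsilon_n$ when $T$ is large in terms of $n$. By (2), $\beta$ is not exact. Thus $H^1(Z)=0$.

**The covers.** The completion $\bar Z$ has three boundary components. They are the connected double covers of the $\Sigma_i$, with deck involutions $\iota_i$. On $J=\{1,\dots,2\ell+2\}$ let
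$$\sigma_1=(12)(34)\cdots,\qquad\sigma_2=(23)(45)\cdots,$$
and let $\sigma_3$ be a product of $\ell$ disjoint transpositions. Glue $\bar Z\times J$ by $(y,s)\sim(\iota_iy,\sigma_is)$ along the $i$-th boundary component. The result is a connected cover $X\to M$.

The preimage $\Sigma_X$ of $\Sigma$ has one two-sided component for each transposition, so $|J|-1+\ell$ in all. The exact sequence
$$0\to\mathbb R\to\mathbb R^{J}\to H^0(\Sigma_X;\mathcal N)\to H^1(X)\to H^1(Z)^{J}=0$$
gives $b_1(X)=\ell$. Covers inherit orientability and lower bounds on the injectivity radius. ∎

## 6. Proof of Theorem C

Let $n$ be large and put $k=(n+1)/2$. We construct a harmonic 2-form by theta lifting, average it over $\Gamma$, and show that the average is nonzero. The main task is to make the estimates uniform in the field and the lattice.

### 6.1. Set-up

By the classification of arithmetic lattices (see [LM]), $\Gamma$ arises from the following data:

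- a totally real field $F$, of degree $\nu$, with adele ring $\mathbb A$;
- a quaternion algebra $B$ over $F$, split at all real places, possibly $M_2(F)$;
- a skew-hermitian right $B$-module $V$ with $\dim_FV=4k$, whose isometry group $G$ is $O(n,1)$ at $v_0$ and $O(n+1)$ at the other real places.

The case $B=M_2(F)$ is that of quadratic forms, and it is the only case when $n$ is even.

The group $\Gamma$ lies in its commensurator, which is the group of similitudes of $V$ modulo $F^\times$. Let $\tilde\Gamma$ be its preimage in the similitude group. The multipliers $\lambda(\gamma)$ are totally positive, because of the signatures. The kernel $\Gamma_1$ of $\lambda:\Gamma\to F^\times/F^{\times2}$ has finite index, since $\Gamma$ is finitely generated.

Let $W=Be\oplus Bf$ be the hermitian hyperbolic plane, and let $H$ be its isometry group, a form of $Sp_4$. Similitudes of $W$ act on row vectors, and
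$$\xi=\begin{pmatrix}a&b\\c&d\end{pmatrix}\quad\Longrightarrow\quad\xi^{-1}=\lambda(\xi)^{-1}\begin{pmatrix}\bar d&\bar b\\\bar c&\bar a\end{pmatrix}. \tag{3}$$
A pair $(\gamma,\xi)$ of similitudes with equal multipliers acts symplectically on $\mathbb W=V\otimes_BW$, by $x\otimes w\mapsto\gamma^{-1}x\otimes w\xi$.

Fix a nontrivial character of $\mathbb A/F$. Let $\omega$ be the Weil representation of $G(\mathbb A)\times H(\mathbb A)$ on the Schwartz space $\mathcal S(V_\mathbb A)$, with $G$ acting linearly. Every element of $Sp(\mathbb W)(F)$ has a unique Weil operator preserving the functional $\theta(\phi)=\sum_{x\in V}\phi(x)$.

When $n$ is even, the local and adelic groups of $H$ are understood to be replaced by their metaplectic covers wherever a representation is evaluated. This does not affect the absolute values estimated below.

### 6.2. The finite places

Fix a maximal order of $B$ and identifications $B_v=M_2(\mathbb R)$ at the real places. Use the standard ones if $B=M_2(F)$.

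At a finite place $\mathfrak p$, with residue field of order $q$, write $B_\mathfrak p=M_r(\Delta)$. Here $\Delta$ is a division algebra with uniformizer $\varpi$, and the order is $M_r(\mathcal O_\Delta)$. Extend the normalized absolute value of $F_\mathfrak p$ to $\Delta$, and use the maximum norm on vectors and matrices. For $s>0$ and a similitude $\xi$ of $W_\mathfrak p$, put
$$\|\xi\|_s=\max(|a|,\,s|b|,\,|c|/s,\,|d|),\qquad N_s(\xi)=\|\xi\|_s\,|\lambda(\xi)|^{-1/2}.$$
The norm $\|\cdot\|_s$ is an operator norm. By (3), $N_s(\xi)^2=\|\xi\|_s\|\xi^{-1}\|_s\ge1$.

**Lemma 6.1.** *There are a lattice $L_\mathfrak p\subset V_\mathfrak p$, preserved by the isometries in $\tilde\Gamma$, and a number $s_\mathfrak p\in q^{\mathbb Z/4}$, with the following property. Let $\phi_\mathfrak p$ be the $L^2$-normalized characteristic function of $L_\mathfrak p$, and let $N_\mathfrak p=N_{s_\mathfrak p}$. Then*
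$$|\langle\omega_\mathfrak p(\gamma,\xi)\phi_\mathfrak p,\phi_\mathfrak p\rangle|\le N_\mathfrak p(\xi)^{-k/8}$$
*for all $\gamma\in\tilde\Gamma$ and all $\xi$ with $\lambda(\xi)=\lambda(\gamma)$. Here $\omega_\mathfrak p(\gamma,\xi)$ is any unitary Weil operator for $(\gamma,\xi)$. For almost all $\mathfrak p$ we have $s_\mathfrak p=1$, and $L_\mathfrak p$ is the completion of a fixed global lattice.*

*Proof.* By Morita equivalence, $\mathbb W_\mathfrak p=V'\otimes_\Delta\Delta^{2r}$ with $\dim_\Delta V'=rk\ge k$. Lattices in $V_\mathfrak p$ stable under the order correspond to $\mathcal O_\Delta$-lattices in $V'$.

*Choice of lattice.* Let $L\mapsto L^\vee$ be the duality for which
$$\mathcal L=L\otimes e\ \oplus\ L^\vee\otimes f$$
is self-dual in $\mathbb W_\mathfrak p$. On the building of $PGL(V')$, duality is an involution commuting with $\Gamma$, and $\Gamma$ has a finite orbit. By the Bruhat–Tits fixed point theorem, they preserve a common simplex, that is, a periodic lattice chain.

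Let $L=L_\mathfrak p$ be a member of this chain. A volume-preserving map that preserves the chain fixes every member. In particular the isometries in $\tilde\Gamma$ fix $L$. For almost all $\mathfrak p$, take the chain of multiples of the global lattice, which is self-dual at $\mathfrak p$.

*Reduction to an index.* For lattices $X,Y$ put $I(X,Y)=[X+Y:X\cap Y]$. The vector $\phi_\mathfrak p$ is an eigenvector of the Heisenberg operators from $\mathcal L$.

Let $\phi'$ be a unit eigenvector for another self-dual lattice $\mathcal L'$. Its translates by representatives of $\mathcal L/(\mathcal L\cap\mathcal L')$ have distinct eigencharacters, so they are orthonormal. Their inner products with $\phi_\mathfrak p$ all have the same modulus. Bessel's inequality gives $|\langle\phi',\phi_\mathfrak p\rangle|^2\le[\mathcal L:\mathcal L\cap\mathcal L']^{-1}$. Hence
$$|\langle\omega_\mathfrak p(\gamma,\xi)\phi_\mathfrak p,\phi_\mathfrak p\rangle|\le I\big(\mathcal L,\mathcal L(\gamma,\xi)\big)^{-1/4}. \tag{4}$$

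*Splitting the index.* Choose the integer $t$ with $L\varpi^{t+1}\subsetneq L^\vee\subset L\varpi^t$. For $j=0,1$ put
$$\Lambda^j=\mathcal O_\Delta^r\oplus\varpi^{t+j}\mathcal O_\Delta^r,\qquad s_j=|\varpi|^{-t-j}.$$
All members of the chain are diagonal in one basis $(x_i)$ of $V'$. Therefore
$$\mathcal L=\bigoplus_i x_i\otimes\Lambda_i,\qquad\mathcal L(\gamma,\xi)=\bigoplus_i x_i\otimes\Lambda_i'\xi,$$
where each $\Lambda_i$ and $\Lambda_i'$ is a multiple of $\Lambda^0$ or $\Lambda^1$ by a power of $\varpi$.

Say that $i$ has *type* $(j',j)$ if $\Lambda_i'$ is a multiple of $\Lambda^{j'}$ and $\Lambda_i$ is a multiple of $\Lambda^j$. Let $n_{j'j}$ count these indices. Since $\gamma^{-1}$ preserves the index $[L\varpi^t:L^\vee]$, we have $n_{01}=n_{10}$.

If $\lambda(\gamma)$ has even valuation, then $\gamma$ is a scalar times a volume-preserving map, so it acts on the chain as a scalar. Hence the types depend only on the parity of this valuation. For even parity only the types $(0,0)$ and $(1,1)$ occur.

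The operator norm of $\xi$ from $\Lambda^{j'}$ to $\Lambda^j$ is
$$\|\xi\|_{j'j}=\max(|a|,\ s_j|b|,\ |c|/s_{j'},\ s_j|d|/s_{j'}).$$
We have $I(X,Y)=[X+Y:X]\,[X+Y:Y]$, and $[X+Y:X]$ is at least the largest $X$-norm of a vector of $Y$. So an index of type $(j',j)$ contributes
$$I(\Lambda_i,\Lambda_i'\xi)\ge\|\xi\|_{j'j}\,\|\xi^{-1}\|_{jj'}. \tag{5}$$

*Choice of $s_\mathfrak p$.* Consider the counts $n_{j'j}$ for odd parity if it occurs in $\tilde\Gamma$, and for even parity otherwise.

Suppose some $n_{jj}\ge k/4$, and take $s_\mathfrak p=s_j$. For every $\gamma$, at least $k/4$ indices have type $(j,j)$. By (5), each contributes at least $N_\mathfrak p(\xi)^2$.

Otherwise $n_{01}=n_{10}\ge k/4$, and we take $s_\mathfrak p=\sqrt{s_0s_1}$. Comparing entries gives
$$\|\xi\|_{s_\mathfrak p}^2\le\|\xi\|_{01}\|\xi\|_{10},\qquad\|\xi\|^2_{s_\mathfrak p}\le\|\xi\|_{00}\|\xi\|_{11},$$
and likewise for $\xi^{-1}$. For every $\gamma$ there are at least $k/4$ disjoint pairs of indices of types $(0,1),(1,0)$ or of types $(0,0),(1,1)$. By (5), each pair contributes at least $N_\mathfrak p(\xi)^4$.

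In both cases the index in (4) is at least $N_\mathfrak p(\xi)^{k/2}$. ∎

### 6.3. A uniform estimate

Choose numbers $s_v>0$ at the real places so that $\prod_vs_v=1$, the product being over all places.

Let $\mathcal X$ be the group of $F$-similitudes of $W$ with totally positive multiplier, modulo $F^\times$. At a real place put
$$\xi_v=\lambda(\xi)^{-1/2}\begin{pmatrix}a&s_vb\\c/s_v&d\end{pmatrix}.$$
This lies in a fixed subgroup $S\cong Sp_4(\mathbb R)$ of $GL_4(\mathbb R)$, independent of all the data. We identify $H(F_v)$ with $S$ by this formula, and write $\xi_\infty=(\xi_v)\in S^\nu$.

Use the Euclidean operator norm on real matrices. If $y\in S$ has singular values $e^{\pm t_1},e^{\pm t_2}$ and $2\times2$ blocks $a,b,c,d$, put
$$N(y)=\|y\|,\qquad j(y)=\cosh t_1\cosh t_2,\qquad\rho(y)=\max(|b|,|c|,|a-d|,|a-\bar a|).$$
Then $j\ge\max(1,N/2)$. The equality $j=1$ holds only on the maximal compact subgroup $S\cap O(4)$, and $\rho$ vanishes only at $\pm1$.

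Fix a compact neighbourhood $Q$ of the identity in $S$, with Haar measure normalized to give it mass 1.

**Lemma 6.2.** *If $k$ exceeds an absolute constant, there is $h\in Q^\nu$ such that*
$$E(h):=\sum_{1\ne\xi\in\mathcal X}\ \prod_{v\mid\infty}j(h_v^{-1}\xi_vh_v)^{-k}\prod_\mathfrak pN_\mathfrak p(\xi)^{-k/8}<1 .$$

*Proof.* At real places write $N_v(\xi)=N(\xi_v)$ and $\rho_v(\xi)=\rho(\xi_v)$.

*Product formula.* Every nonzero $x\in B$ satisfies $\prod_v|x|_v\ge1$. If $B=M_2(F)$, use a nonzero entry of $x$. Otherwise use $|x|_v^2\ge|\operatorname{nrd}x|_v$.

For nonscalar $\xi$, apply this to a nonzero element among $b,\ c,\ a-d,\ a-\bar a$. Since $\prod s_v=\prod|\lambda(\xi)|_v=1$, we obtain
$$\prod_{v\mid\infty}\rho_v(\xi)\prod_\mathfrak pN_\mathfrak p(\xi)\ge1. \tag{6}$$

*Local counting.* In the projective similitude group at $\mathfrak p$, the set $K_\mathfrak p=\{N_\mathfrak p=1\}$ is a compact open subgroup. The other values of $N_\mathfrak p$ have the form $q^{t/4}$ with $t\ge1$ an integer.

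Scale an element with $N_\mathfrak p(\xi)=q^{t/4}$ so that $q^{-1}<\|\xi\|\le1$, where $\|\cdot\|=\|\cdot\|_{s_\mathfrak p}$. Then $\|\xi^{-1}\|<q^{1+t/2}$. So $\|\xi'-\xi\|\le q^{-t-2}$ implies $\xi'\in\xi K_\mathfrak p$. The unit ball is a lattice of rank 16, so at most $q^{16(t+2)}\le q^{48t}$ cosets have this value of $N_\mathfrak p$. Thus
$$\prod_\mathfrak p\ \sum_{\xi K_\mathfrak p}N_\mathfrak p(\xi)^{-200}\le\prod_\mathfrak p\sum_{t\ge0}q^{-2t}=\zeta_F(2)\le2^\nu .$$

*Packing.* Fix a neighbourhood $U$ of the identity in $S/\pm1$ with $N\le2$ on $U$ and $\rho<1$ on $UU^{-1}$. By (6), the adelic sets $\xi\cdot(U^\nu\times\prod K_\mathfrak p)$, for $\xi\in\mathcal X$, are disjoint. The function $N^{-200}$ is integrable on $S$. Integrating $\prod_vN_v^{-200}$ over these disjoint sets gives
$$\sum_{\xi\in\mathcal X}\prod_vN_v(\xi)^{-200}\le C^\nu \tag{7}$$
with an absolute constant $C$.

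*Averaging.* Define
$$f_k(y)=\rho(y)\,N(y)^{200}\int_Qj(h^{-1}yh)^{-k}\,dh .$$
For $k>201$ these functions are continuous, vanish at infinity, and decrease with $k$. They tend to zero pointwise. Indeed $\rho(\pm1)=0$, and any other $y$ fixes only a null set of the symmetric space of $S$. By Dini's theorem, $\eta_k=\sup f_k$ tends to 0.

For $k\ge8\cdot201$, inequalities (6) and (7) give
$$\int_{Q^\nu}E(h)\,dh\le\eta_k^\nu\sum_{\xi\ne1}\ \prod_{v\mid\infty}N_v(\xi)^{-200}\prod_\mathfrak pN_\mathfrak p(\xi)^{1-k/8}\le(C\eta_k)^\nu .$$
This is less than 1 as soon as $C\eta_k<1$. ∎

### 6.4. Harmonic theta lifts

At each real place the dual pair is $O(E)\times Sp_4(\mathbb R)$, acting on $\mathcal S(E^2)$, where $E$ is a real quadratic space of dimension $2k$. At the definite places let $\phi_v$ be the Gaussian. At $v_0$ take the Kudla–Millson form [KM]
$$\phi_{v_0}(x,y)=\sum_{1\le\alpha<\beta\le n}(x_\alpha y_\beta-x_\beta y_\alpha)\,e^{-\pi(|x|^2+|y|^2)}\ e^*_\alpha\wedge e^*_\beta .$$
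Here $|\cdot|$ is the standard positive majorant, and the $e_\alpha^*$ are an orthonormal coframe at the base point of $\mathbb H^n$. Put $\phi_\infty=\bigotimes\phi_v$, normalized to have norm 1.

Each $\phi_v$ transforms by $\det^{\pm k}$ under a maximal compact subgroup $U(2)$ [KM]. After translating by an element of $S$, we may take this subgroup to be $S\cap O(4)$.

Let $\kappa$ be the normalized matrix coefficient of the minimal $K$-type of the corresponding holomorphic or antiholomorphic discrete series of $S^\nu$. Then
$$|\kappa(y)|=\prod_{v\mid\infty} j(y_v)^{-k},$$
which is integrable for large $k$. On the diagonal torus, a Gaussian integral gives
$$\langle\omega(y)\phi_\infty,\phi_\infty\rangle=\kappa(y)\,j(y_{v_0})^{-1},$$
and the Cartan decomposition extends this to all $y$. Hence the $L^2$-vector
$$\Phi=\int_{S^\nu}\overline{\kappa(y)}\,\omega(y)\phi_\infty\,dy$$
satisfies $\langle\Phi,\phi_\infty\rangle>0$, so $\Phi\ne0$. By Schur orthogonality, $\langle\omega(y)\Phi,\Phi\rangle=\kappa(y)\|\Phi\|^2$.

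For $h\in S^\nu$, a finite-adelic Schwartz function $\phi$, and $g\in O(n,1)$, define
$$\Theta(h,\phi)(g)=\int_{S^\nu}\theta\big(\omega(g,hy)\phi_\infty\otimes\phi\big)\,\overline{\kappa(y)}\,dy .$$

This integral converges. Every $S$-translate of $\phi_{v_0}$ vanishes on linearly dependent pairs, because $\bigwedge^2\mathbb R^n$ has no nonzero $O(n-1)$-fixed vector. The theta series therefore has only terms of full rank, and it decays rapidly on Siegel sets of $H$. So it is bounded in $y$, locally uniformly in $g$, and the same holds for its derivatives.

Thus $\Theta(h,\phi)$ is a 2-form on $\mathbb H^n$, invariant under a congruence subgroup.

It is harmonic. In the Weil representation, the Casimir operator of $O(E)$ is an affine function of the Casimir operator of $Sp_4$, with coefficients depending only on $\dim E$. This function vanishes on the discrete series of weight $k$. Indeed, for definite $E$ the Gaussian generates that representation and is $O(E)$-invariant. Integration by parts and Kuga's lemma now give $\Delta\Theta=0$.

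Let $\langle\ ,\ \rangle$ also denote the volume-normalized $L^2$ product of forms on any compact quotient on which both are defined.

**Lemma 6.3.** *With $\omega_f$ the finite part of $\omega$,*
$$\langle\Theta(h_1,\phi_1),\Theta(h_2,\phi_2)\rangle=\|\Phi\|^2\sum_{\xi\in H(F)}\kappa(h_2^{-1}\xi_\infty h_1)\,\langle\omega_f(\xi)\phi_1,\phi_2\rangle .$$

*Proof.* Write $[H]=H(F)\backslash H(\mathbb A)$. For a cusp form $P$ on $H$ and $\psi\in\mathcal S(V_\mathbb A)$, put
$$\theta(\psi,P)(g)=\int_{[H]}\theta(\omega(g,y)\psi)\,\overline{P(y)}\,dy .$$
Let $G^{sc}$ be the simply connected cover of the identity component of $G$, and give $[G^{sc}]$ mass 1. Since $n$ is large, we are in the range of absolute convergence of the Rallis inner product formula [Ra, Li]:
$$\int_{[G^{sc}]}\theta(\psi_1,P_1)\,\overline{\theta(\psi_2,P_2)}=\int_{H(\mathbb A)}\langle\omega(y)\psi_1,\psi_2\rangle\int_{[H]}\overline{P_1(zy)}\,P_2(z)\,dz\,dy. \tag{8}$$

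This is usually stated with $G$ in place of $G^{sc}$. The group enters only through Weil's Siegel formula for the doubled pair. Weil proves that formula [We, Théorème 5] for any probability measure on the compact space $[G]$ that is invariant under a suitable subgroup of one $G(F_v)$. The subgroup must be transitive on the full-rank points with each given Gram matrix, and the zero Gram matrix must occur at $v$.

Take $v$ finite and split in $B$. The points are then linearly independent 4-tuples in a quadratic space of large dimension, so the zero Gram matrix occurs. The image $\Omega$ of $G^{sc}(F_v)$ is transitive by Witt's theorem and (Q1), since each stabilizer contains the orthogonal group of a ternary space. So (8) holds as written.

Choose a small compact open subgroup $K'\subset H(\mathbb A_f)$ fixing $\phi_1$ and $\phi_2$, and put
$$p_i(y)=\kappa(h_i^{-1}y_\infty)\,\frac{1_{K'}(y_f)}{\operatorname{vol}K'},\qquad P_i(y)=\sum_{\xi\in H(F)}p_i(\xi y),\qquad\psi_i=\phi_\infty\otimes\phi_i .$$
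The $P_i$ are Poincaré series of integrable discrete series coefficients, so they are cusp forms. Unfolding gives $\theta(\psi_i,P_i)=\Theta(h_i,\phi_i)$.

Apply (8) to each component of $\phi_\infty$ and sum. By strong approximation the left side becomes the inner product of the two forms. The right side unfolds to
$$\sum_{\xi\in H(F)}\langle\omega(\xi)\,\omega(\bar p_1)\psi_1,\ \omega(\bar p_2)\psi_2\rangle .$$
Since $\omega(\bar p_i)\psi_i=\omega(h_i)\Phi\otimes\phi_i$, the lemma follows. ∎

### 6.5. Conclusion

Take $\phi=\bigotimes\phi_\mathfrak p$ from Lemma 6.1 and $h$ from Lemma 6.2, and put $\Theta=\Theta(h,\phi)$. Elements of $\Gamma_1$ are represented by isometries, which fix $\phi$. So $\Theta$ is $\Gamma_1$-invariant, and
$$\Xi=\sum_{\gamma\in\Gamma/\Gamma_1}\gamma_*\Theta$$
is a $\Gamma$-invariant harmonic 2-form. Choose representatives $\gamma\in\tilde\Gamma$, with $\gamma=1$ for the trivial coset.

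For a rational pair $(\gamma,\xi)$ with equal multipliers, factor its Weil operator as $\omega(\gamma_\infty,\xi_\infty)\otimes\omega_f(\gamma,\xi)$, where $\gamma_\infty=\gamma/\sqrt{\lambda(\gamma)}$. Taking $\xi^0=\operatorname{diag}(1,\lambda(\gamma))$, the invariance of $\theta$ gives
$$\gamma_*\Theta=\Theta\big(\xi^0_\infty h,\ \omega_f(\gamma,\xi^0)\phi\big).$$
By Lemma 6.3,
$$\frac{\langle\Xi,\Theta\rangle}{\|\Phi\|^2}=\sum_{\gamma\in\Gamma/\Gamma_1}\ \sum_{\lambda(\xi)=\lambda(\gamma)}\kappa(h^{-1}\xi_\infty h)\,\langle\omega_f(\gamma,\xi)\phi,\phi\rangle .$$

Distinct cosets have multipliers in distinct square classes. So each element of $\mathcal X$ occurs at most twice in this double sum, as $\pm\xi$.

Scalar $\xi$ occur only for $\gamma=1$, with $\xi=\pm1$. Each of these two terms equals $+1$. Indeed, $-1\in H$ and $-1\in G$ have the same image in $Sp(\mathbb W)$, and both $\phi_\infty$ and $\phi$ are even functions. This is where the degree matters: the Kudla–Millson form of degree one is odd, and the two terms would cancel.

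By Lemma 6.1, the remaining terms have total absolute value at most $2E(h)$. Therefore
$$|\langle\Xi,\Theta\rangle|\ge2\,\|\Phi\|^2\,(1-E(h))>0 .$$
So $\Xi$ is a nonzero harmonic 2-form on the compact orbifold $\Gamma\backslash\mathbb H^n$, and $b_2(\Gamma)>0$. ∎

**What is not settled.** We do not obtain orientable examples in Theorem A for $n=4$. Theorem C leaves open rational homology spheres of odd dimension $5\le n<n_0$, and non-arithmetic ones.
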